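\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\g}{\mathfrak g}
\newcommand{\gc}{\mathfrak g_{\mathbb C}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fl}{\mathfrak l}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathrm G}
\newcommand{\Gc}{\mathrm G_{\mathbb C}}
\newcommand{\Or}{\mathcal O}
\newcommand{\Oc}{\mathbb O}
\newcommand{\Fl}{\mathcal P}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Fourier restriction to nilpotent orbits]{Fourier restriction to the nilpotent orbits\\ of a real simple Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

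\begin{abstract}
We prove the sharp $L^2$ Fourier restriction theorem for every nilpotent orbit in every real simple Lie algebra $\g$. If $\g$ has dimension $n$ and the orbit has dimension $2d$, the Fourier transform maps $L^p(\g)$ into $L^2$ of the invariant measure exactly when $p=2n/(2n-d)$. The main step is a Hardy--Littlewood--Sobolev inequality for a family of invariant kernels that are singular along the discriminant. We also show that an irreducible unitary representation of Gelfand--Kirillov dimension $d$ sends all compactly supported $L^p$ functions to Hilbert--Schmidt operators if and only if $p\geq 2n/(2n-d)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a non-compact real simple Lie algebra of dimension $n$, identified with its dual by the Killing form. Let $\Or\subseteq\g$ be a non-zero nilpotent orbit of dimension $2d$. It carries an invariant measure $\mu_\Or$, which is locally finite on $\g$, \cite{Rao}. The $L^2$ restriction problem for $\Or$ asks for the exponents $p$ such that
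\begin{equation}\label{restriction}
\Big(\int_\Or|\hat f|^2\,d\mu_\Or\Big)^{1/2}\leq C\,\|f\|_{L^p(\g)}\qquad (f\in C_c^\infty(\g)).
\end{equation}
Since $\Or$ is a cone, the only candidate is
\begin{equation}\label{exponent}
p_d=\frac{2n}{2n-d}.
\end{equation}
The problem has a counterpart on a Lie group $\G$ with Lie algebra $\g$. There the orbit is replaced by an irreducible unitary representation $\Pi$, and the left hand side of \eqref{restriction} by the Hilbert--Schmidt norm of $\Pi(f)$.

For $\g=\mathfrak{sl}_2(\R)$ the orbit is a half of the light cone in $\R^3$, and \eqref{restriction} with $p=6/5$ is Strichartz's inequality for the wave equation. Strichartz \cite{Strichartz} solved the problem for all quadrics, after Stein and Tomas \cite{Tomas} had solved it for the sphere. In higher codimension sharp results are known for special classes of manifolds, see for example \cite{Christ, Mockenhaupt}. The quadratic surface of \cite{BakLee, Oberlin} is closely related to the minimal orbit of a real symplectic Lie algebra. Harris, Hou and Huang \cite{HHH} have recently proved a Stein--Tomas theorem for the regular orbits of the isotropy representation of a Riemannian symmetric space. Those orbits are compact and smooth. A nilpotent orbit is unbounded, its closure is singular, and $\hat\mu_\Or$ is in general unbounded near the zeros of the discriminant. To our knowledge \eqref{restriction} was open outside a few examples of quadratic type.

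Our main result, Theorem \ref{main}, states that \eqref{restriction} holds with $p=p_d$ for all $\g$ and all $\Or$. The exceptional Lie algebras are included, and so are the complex ones, viewed as real. Theorem \ref{HS} answers the question on the group for compactly supported functions. If $\Pi$ has Gelfand--Kirillov dimension $d$, then $\Pi(f)$ is a Hilbert--Schmidt operator for every compactly supported $f\in L^p(\G)$ if and only if $p\geq p_d$.

Both theorems come from an estimate for a positive kernel. Using the Springer correspondence, we dominate $\hat\mu_\Or$ and the character of $\Pi$ by an explicit function $k$, built from the Jacobson--Morozov grading. The link between invariant distributions and the Springer correspondence is due to Hotta and Kashiwara \cite{HK}, Rossmann \cite{Rossmann} and Wallach \cite{Wallach}. We then prove that the convolution with $k$ is bounded from $L^{p_d}$ to its dual (Theorem \ref{HLS}). The analytic tool is Guth's visibility lemma \cite{Guth}, developed further in \cite{CV, Zhang}. We use it in the form given by Gressman \cite{Gressman}, to whom the idea of applying it to averaging operators is due. It reduces Theorem \ref{HLS} to an inequality between determinants of Hermitian forms. A convexity argument in the spirit of Kempf and Ness \cite{KN} reduces that inequality to a count of roots.

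In section \ref{sec:kernel} we define $k$ and estimate the invariant distributions whose Fourier transform has nilpotent support. Section \ref{sec:forms} contains the inequality for Hermitian forms, and section \ref{sec:HLS} the convolution estimate. The two restriction theorems are deduced in section \ref{sec:restriction}. The count of roots, which is the only step that uses the classification of root systems, is carried out in Appendix A.

\section{Invariant distributions with a nilpotent spectrum}\label{sec:kernel}

Let $\Gc$ be the adjoint group of $\gc$ and let $\ft\subseteq\gc$ be a Cartan subalgebra, of dimension $r$. Denote by $\Phi$ its root system and by $W$ the Weyl group. Fix a system $\Phi^+$ of positive roots and set $\pi=\prod_{\alpha\in\Phi^+}\alpha$. A \emph{chamber} is a connected component of the set of the regular elements in a Cartan subalgebra of $\g$. We view each chamber as a subset of $\ft$ by means of an element of $\Gc$. Orbits and invariance on $\g$ refer to the connected adjoint group of $\g$, under which there are finitely many conjugacy classes of chambers. The Fourier transform is defined by the Killing form. The letters $c$ and $C$ stand for positive constants.

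Fix a non-zero nilpotent $\Gc$-orbit $\Oc\subseteq\gc$ that meets $\g$, and let $2d$ be its complex dimension. Let $h\in\ft$ be the dominant neutral element of an $\mathfrak{sl}_2$-triple through $\Oc$, and let $\gc=\bigoplus_{j\in\Z}\g_j$ be the eigenspace decomposition for $\ad h$. As is well known, \cite{CM},
\[
\overline\Oc=\Gc.\g_{\geq2},\qquad d=\dim\g_{\geq2}+\tfrac12\dim\g_1 .
\]
For $h'\in Wh$ and $\alpha$ in the real span of $\Phi$, set
\[
\psi_{h'}(\alpha)=\tfrac12\min(|\alpha(h')|,2),\qquad \psi=\psi_h .
\]
Also, set $\psi_j=\frac12\min(j,2)$ for $j>0$. Then $d=\sum_{\alpha\in\Phi^+}\psi(\alpha)$. Define
\begin{equation}\label{kernel}
k(z)=\sum_{h'\in Wh}\ \prod_{\alpha\in\Phi^+}|\alpha(z)|^{-\psi_{h'}(\alpha)}\qquad(z\in\ft\ \text{regular}).
\end{equation}
This function is $W$-invariant and homogeneous of degree $-d$. We extend it to a $\Gc$-invariant function on the regular semisimple elements of $\gc$.

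For an irreducible representation $\sigma$ of $W$, let $\Oc_\sigma$ be the nilpotent orbit attached to $\sigma$ by the Springer correspondence. We normalize it so that the trivial representation corresponds to the regular orbit. Let $\D(\gc)$ and $\D(\ft)$ be the algebras of the differential operators with polynomial coefficients. Let $\mathcal M$ be the quotient of $\D(\gc)$ by the left ideal generated by the vector fields of the adjoint action, and let $\delta:\D(\gc)^{\Gc}\to\D(\ft)^W$ be Harish-Chandra's homomorphism. We shall use the following known facts.

\begin{thm}\label{known}
\begin{enumerate}
\item[(a)] \cite{HC1} Let $T$ be an invariant tempered distribution on $\g$ such that $\hat T$ is supported in the nilpotent cone. Then $T$ is a locally integrable function, and on each chamber $\pi T$ is a polynomial, called a numerator of $T$. For $P\in\D(\gc)^{\Gc}$, the numerators of $PT$ are the images under $\delta(P)$ of those of $T$.
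\item[(b)] \cite{Wallach, LS1, LS2} The map $\delta$ induces an isomorphism of $\mathcal M^{\Gc}$ onto $\D(\ft)^W$. Moreover $\C[\ft]=\bigoplus_\sigma\sigma\otimes V_\sigma$, where each $V_\sigma$ is a simple $\D(\ft)^W$-module.
\item[(c)] \cite{HK, LS3, Levasseur} The $\D(\gc)$-module $\mathcal M\otimes_{\D(\ft)^W}V_\sigma$ is simple, and the support of its Fourier transform is $\overline{\Oc_\sigma}$.
\item[(d)] \cite{BM} The representation $\sigma$ does not occur in the polynomials on $\ft$ of degree less than $|\Phi^+|-\frac12\dim\Oc_\sigma$.
\item[(e)] \cite[\S 8]{Lusztig} Let $\fl\supseteq\ft$ be a Levi subalgebra. If $\sigma'$ occurs in the restriction of $\sigma$ to the Weyl group of $\fl$, then the orbit $\Oc_{\sigma'}\subseteq\fl$ is contained in $\overline{\Oc_\sigma}$.
\end{enumerate}
\end{thm}

We say that an entire function $\phi$ on $\ft$ is \emph{of type} $\Oc$ if $\Oc_\sigma\subseteq\overline\Oc$ for every $\sigma$ that occurs in the span of $W\phi$.

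\begin{lem}\label{type}
If $T$ is an invariant tempered distribution and $\hat T$ is supported in $\overline\Oc\cap\g$, then the numerators of $T$ are of type $\Oc$.
\end{lem}
\begin{proof}
By Theorem \ref{known}(a), taking the numerators embeds $\D(\gc)^{\Gc}T$ into a finite sum of copies of $\C[\ft]$. By (b) this module is semisimple, and it contains $V_\sigma$ whenever $\sigma$ occurs in the $W$-span of a numerator of $T$. Its elements are invariant distributions. Hence we obtain a non-zero homomorphism
\[
\mathcal M\otimes_{\D(\ft)^W}V_\sigma\to\D(\gc)T,
\]
which is injective by (c). Every element of $\D(\gc)\hat T$ has finite order and is supported in $\overline\Oc\cap\g$, so it is annihilated by a power of the ideal of $\overline\Oc$. Now (c) shows that $\Oc_\sigma\subseteq\overline\Oc$.
\end{proof}

\begin{lem}\label{chain}
Let $\ft\subseteq\fl_1\subseteq\dots\subseteq\fl_r=\gc$ be Levi subalgebras, with root systems $\Phi_j$. Let $\Oc_j$ be a nilpotent orbit in $\fl_j$. Suppose that $\Oc_j\subseteq\overline{\Oc_{j+1}}$ for $j<r$ and that $\Oc_r\subseteq\overline\Oc$. Then there is $h'\in Wh$ such that
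\[
\tfrac12\dim\Oc_j\leq\sum_{\alpha\in\Phi_j^+}\psi_{h'}(\alpha)\qquad(1\leq j\leq r).
\]
\end{lem}
\begin{proof}
Let $\fl\supseteq\ft$ be a Levi subalgebra, $\mathrm L\subseteq\Gc$ the corresponding subgroup, and $h'\in Wh$. Grade $\fl$ by $\ad h'$, let $\mathrm Q\subseteq\mathrm L$ be the parabolic subgroup with Lie algebra $\fl_{\geq0}$, and set $X(\fl,h')=\mathrm L.\fl_{\geq2}$. This set is closed. Its dimension is at most $\dim\fl_{\geq1}+\dim\fl_{\geq2}$, which is twice the sum of $\psi_{h'}$ over the positive roots of $\fl$. So it suffices to find $h'$ such that $\Oc_j\subseteq X(\fl_j,h')$ for all $j$.

Let $\fl'$ be a Levi subalgebra with $\ft\subseteq\fl'\subseteq\fl$, and let $e\in\fl'\cap X(\fl,h')$. The variety $\{g\mathrm Q\in\mathrm L/\mathrm Q: e\in g.\fl_{\geq2}\}$ is non-empty, projective and stable under the connected center of $\mathrm L'$. Hence it contains a fixed point of that torus. Such a point lies in $\mathrm L'w\mathrm Q$ for some $w$ in the Weyl group of $\fl$. Therefore $e\in X(\fl',wh')$.

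Replacing $h'$ by $wh'$ does not change $X(\fl'',h')$ for $\fl''\supseteq\fl$. Since $\Oc_r\subseteq X(\gc,h)$, the lemma follows by descending induction on $j$.
\end{proof}

\begin{pro}\label{bound}
If $\phi$ is an entire function of type $\Oc$, then $|\phi(z)/\pi(z)|\leq C\,k(z)$ for all regular $z$ in the unit ball of $\ft$.
\end{pro}
\begin{proof}
Given $z$, choose roots $\alpha_1,\dots,\alpha_r$ successively, so that $\alpha_j$ minimizes $|\alpha(z)|$ among the roots outside the span of $\alpha_1,\dots,\alpha_{j-1}$. There are finitely many such sequences, so our constants may depend on the sequence. Let $\Phi_j$ be the set of the roots in the span of $\alpha_1,\dots,\alpha_j$, let $W_j$ be its Weyl group, and set $s_j=|\alpha_j(z)|$. Let $s_{r+1}$ be a constant that bounds all the roots on the unit ball. Then $s_1\leq\dots\leq s_{r+1}$ and
\begin{equation}\label{sizes}
s_j\leq|\alpha(z)|\leq Cs_j\qquad(\alpha\in\Phi_j\setminus\Phi_{j-1}).
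\end{equation}
Let $\xi_1,\dots,\xi_r$ be obtained from the $\alpha_j$ by the Gram--Schmidt process. Then $|\xi_j(z)|\leq Cs_j$. The group $W_j$ preserves the span of $\xi_1,\dots,\xi_j$ and fixes the remaining $\xi_i$.

The central idempotents of the group algebras of $W_1\subseteq\dots\subseteq W_r=W$ commute. After splitting $\phi$ into finitely many summands, we may therefore assume that $\phi\neq0$ is isotypic under each $W_j$, say of type $\sigma_j$. Then $\sigma_j$ occurs in the restriction of $\sigma_{j+1}$. By Theorem \ref{known}(e), Lemma \ref{chain} applies to the orbits $\Oc_{\sigma_j}$. Let $h'$ be the resulting element and set
\[
b_0=0,\qquad b_j=\sum_{\alpha\in\Phi_j^+}(1-\psi_{h'}(\alpha)).
\]
By Theorem \ref{known}(d), every monomial $\xi^a$ in the Taylor series of $\phi$ satisfies $a_1+\dots+a_j\geq b_j$ for all $j$. Hence
\[
|\xi^a(z)|\leq C^{|a|}\prod_{j=1}^r\Big(\frac{s_j}{s_{j+1}}\Big)^{a_1+\dots+a_j}
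\leq C^{|a|}\prod_{j=1}^r\Big(\frac{s_j}{s_{j+1}}\Big)^{b_j}.
\]
Since $\phi$ is entire, we may sum over $a$. By \eqref{sizes},
\[
|\phi(z)|\leq C\prod_{j=1}^rs_j^{b_j-b_{j-1}}\leq C\prod_{\alpha\in\Phi^+}|\alpha(z)|^{1-\psi_{h'}(\alpha)}\leq C\,|\pi(z)|\,k(z).\qedhere
\]
\end{proof}

\section{An inequality for Hermitian forms on a graded Lie algebra}\label{sec:forms}

Let $H_\alpha\in\ft$ be the coroot of $\alpha$. Fix a compact real form $\mathrm U$ of $\Gc$ whose Lie algebra contains all the $iH_\alpha$, and a $\mathrm U$-invariant positive Hermitian form $q^0$ on $\gc$. Let $E_\alpha$ be a root vector of length one. The form $q^0$ induces a form on each subquotient of $\gc$. If $q$ is another positive Hermitian form on such a space, we write
\[
|w|_q=q(w)^{1/2},\qquad v(q)=(\det q/\det q^0)^{1/2}.
\]
All the constants in this section are independent of the variable forms.

A subset $R\subseteq\Phi$ is a \emph{parabolic subsystem} if it is the intersection of $\Phi$ with a linear subspace. Let $R^\perp$ be the set of the roots orthogonal to $R$, and put
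\begin{equation}\label{N}
N(R)=\tfrac12|R|+\tfrac12|\Phi\setminus R^\perp|+\rank R.
\end{equation}
The following lemma is proved in Appendix A.

\begin{lem}\label{roots}
For every parabolic subsystem $R$,
\[
\frac nd\sum_{\alpha\in R\cap\Phi^+}\psi(\alpha)\leq N(R).
\]
\end{lem}

For a positive Hermitian form $q$ on $\ft$, set
\[
t^+(\alpha)=\log|H_\alpha|_q,\qquad t^-(\alpha)=-\log\sup_{|H|_q=1}|\alpha(H)|,\qquad\tau=\log v(q).
\]
If $\alpha$ and $\beta$ are not orthogonal, then $|\alpha(H_\beta)|\geq1$, and therefore
\begin{equation}\label{pm}
t^-(\alpha)\leq t^+(\beta).
\end{equation}

\begin{lem}\label{cartan}
With the above notation,
\[
\frac nd\sum_{\alpha\in\Phi^+}\psi(\alpha)t^-(\alpha)\leq\sum_{\alpha\in\Phi^+}\big(t^-(\alpha)+t^+(\alpha)\big)+\tau+C.
\]
\end{lem}
\begin{proof}
Multiplying $q$ by $e^{2s}$ adds $ns$ to both sides. Hence we may assume that $t^-\geq0$. For $s\geq0$, let $R_s$ be the set of the roots in the span of $\{\alpha:t^-(\alpha)>s\}$. Each element of $R_s$ is a linear combination, with bounded coefficients, of roots with $t^->s$. So $t^->s-C$ on $R_s$. Together with \eqref{pm} this gives
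\[
t^-(\alpha)\leq\int_0^\infty\mathbf 1_{R_s}(\alpha)\,ds\leq t^-(\alpha)+C,\qquad
\int_0^\infty\mathbf 1_{\Phi\setminus R_s^\perp}(\alpha)\,ds\leq t^+(\alpha).
\]
Choose roots $\alpha_1,\dots,\alpha_r$ so that $\alpha_j$ maximizes $t^-$ outside the span of its predecessors. By Hadamard's inequality for the form dual to $q$,
\[
\int_0^\infty\rank R_s\,ds=\sum_{j=1}^rt^-(\alpha_j)\leq\tau+C.
\]
It remains to apply Lemma \ref{roots} to $R_s$ and to integrate over $s$.
\end{proof}

\begin{pro}\label{graded}
Let $q_i$ $(i\in\Z)$ and $\eta_j$ $(j>0)$ be positive Hermitian forms on $\g_i$ and on $\g_{-j}$ respectively. Suppose that
\begin{equation}\label{bracket}
|[b,w]|_{q_{i-j}}\leq|b|_{\eta_j}|w|_{q_i}\qquad(b\in\g_{-j},\ w\in\g_i).
\end{equation}
Then
\[
\prod_{j>0}\Big(\frac{v(\eta_j)}{v(q_{-j})}\Big)^{\psi_j}\geq c\,\Big(\prod_{i\in\Z}v(q_i)\Big)^{-d/n}.
\]
\end{pro}
\begin{proof}
The families $(q_i,\eta_j)$ of positive Hermitian forms constitute a complete simply connected Riemannian manifold of non-positive curvature. In a basis that diagonalizes two given forms, the geodesic between them is $s\mapsto\sum_la_l^{1-s}b_l^s|w_l|^2$. Consider the families that satisfy \eqref{bracket} and have the same values $v(q_i)$, $v(\eta_j)$ as the given one. They form a closed set, which is geodesically convex by complex interpolation of bilinear maps. This set is stable under the centralizer $\mathrm U^h$ of $h$ in $\mathrm U$. That group acts by isometries and fixes the family induced by $q^0$. The unique point of our set nearest to this family is therefore fixed as well. Thus we may assume that all the forms are $\mathrm U^h$-invariant.

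Put $q=\bigoplus q_i$ and $\eta=\bigoplus\eta_j$. Since $\mathrm U^h$ contains the maximal torus, $\ft$ and the root spaces are mutually orthogonal for $q$, and the root spaces are orthogonal for $\eta$. Define $t^\pm$ and $\tau$ by the restriction of $q$ to $\ft$, and set
\[
\lambda_\alpha=\log|E_\alpha|_q,\qquad x_\alpha=\log|E_{-\alpha}|_q-\log|E_{-\alpha}|_\eta\quad(\alpha(h)>0).
\]
We have to show that
\begin{equation}\label{goal}
\frac nd\sum_{\alpha(h)>0}\psi(\alpha)x_\alpha\leq\sum_{\alpha\in\Phi^+}(\lambda_\alpha+\lambda_{-\alpha})+\tau+C.
\end{equation}

Suppose $\alpha(h)>0$. Apply \eqref{bracket} with $b=E_{-\alpha}$, first to $w\in\ft$ and then to $w=E_\alpha$. This gives
\[
x_\alpha\leq t^-(\alpha),\qquad\lambda_\alpha+\lambda_{-\alpha}\geq x_\alpha+t^+(\alpha)-C.
\]
Suppose $\alpha(h)=0$. Then $\mathrm U^h$ contains a subgroup that acts irreducibly on the span of $E_\alpha$, $H_\alpha$, $E_{-\alpha}$. So $q$ is proportional to $q^0$ on that span, and by \eqref{pm},
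\[
\lambda_\alpha+\lambda_{-\alpha}\geq2t^+(\alpha)-C\geq t^-(\alpha)+t^+(\alpha)-C.
\]
Adding these inequalities, we get
\[
\sum_{\alpha\in\Phi^+}(\lambda_\alpha+\lambda_{-\alpha})+\tau\geq
\sum_{\alpha\in\Phi^+}\big(t^-(\alpha)+t^+(\alpha)\big)+\tau-\sum_{\alpha(h)>0}\big(t^-(\alpha)-x_\alpha\big)-C.
\]
The terms of the last sum are non-negative. Also $\frac nd\psi(\alpha)\geq1$ when $\alpha(h)>0$, because $\psi(\alpha)\geq\frac12$ and $n\geq2d$. Hence the inequality persists if we multiply each of these terms by $\frac nd\psi(\alpha)$. Now \eqref{goal} follows from Lemma \ref{cartan}.
\end{proof}

Let $\Fl$ be the variety of the filtrations $F=(F^i)_{i\in\Z}$ of $\gc$ that are conjugate to $(\g_{\geq i})_{i\in\Z}$. It is a flag variety, so $\mathrm U$ acts on it transitively. Its tangent space at $F$ is $\gc/F^0$. A tangent vector $b$ moves the subspace $F^i$ with velocity $\ad b:F^i\to\gc/F^i$. Given $F$ and a positive Hermitian form $q$ on $\gc$, define
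\begin{equation}\label{eta}
\eta_q(b)=\sum_i\|\ad b:F^i\to\gc/F^i\|^2\qquad(b\in\gc/F^0),
\end{equation}
where the Hilbert--Schmidt norms are computed with respect to $q$. This form is positive, because $F^0$ is its own normalizer. For a form $q$ on $\gc$, let $v_i(q)$ be the value of $v$ at the form induced on $F^i/F^{i+1}$. Then $v(q)=\prod_iv_i(q)$, and each $v_i$ is increasing in $q$. For $i<0$ we use the same notation for forms on $\gc/F^0$.

\begin{cor}\label{filtered}
For all $F\in\Fl$ and all positive Hermitian forms $q$ on $\gc$,
\[
\prod_{j>0}\Big(\frac{v_{-j}(\eta_q)}{v_{-j}(q)}\Big)^{\psi_j}\geq c\,v(q)^{-d/n}.
\]
\end{cor}
\begin{proof}
After a conjugation by $\mathrm U$ we may assume that $F^i=\g_{\geq i}$, and identify $F^i/F^{i+1}$ with $\g_i$. Let $j>0$ and $b\in F^{-j}$. The map $\g_i\to\g_{i-j}$ induced by $\ad b$ is a subquotient of $\ad b:F^i\to\gc/F^i$. Hence its operator norm is at most $\eta_q(b)^{1/2}$. This map depends only on $b$ modulo $F^{-j+1}$. Therefore the forms induced by $q$ and $\eta_q$ satisfy \eqref{bracket}, and Proposition \ref{graded} applies.
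\end{proof}

\section{A Hardy--Littlewood--Sobolev inequality on a simple Lie algebra}\label{sec:HLS}

Let $u=(u_1,\dots,u_l)$ be a smooth map defined on an open subset of $\R^n$, and let $\omega$ be a basis of $\R^n$. Denote by $\|du\|_\omega$ the square root of the sum of the squares of the $l\times l$ minors of $du$ in that basis. For the standard basis we write $\|du\|$. Here is the form of the visibility lemma that we need.

\begin{lem}\label{visibility}\cite[Lemma 1]{Gressman}
Let $\rho\geq0$ be a Borel function on $\R^n$, with bounded support and with integral $1$. After a modification of $\rho$ on a null set, there is a Borel field of bases $\omega(x)$, with $|\det\omega(x)|=1$, such that
\[
\int_{\{P=0,\ \|dP\|\neq0\}}\rho^{(n-l)/n}\,\frac{\|dP\|_\omega}{\|dP\|}\,d\mathcal H^{n-l}\leq C_n\prod_{i=1}^l\deg P_i
\]
for all $1\leq l\leq n$ and all polynomial maps $P:\R^n\to\R^l$.
\end{lem}

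Where $\rho(x)>0$, let $q_x$ be the quadratic form for which $\rho(x)^{-1/n}\omega(x)$ is an orthonormal basis. Then $\det q_x=\rho(x)^2$. We say that an analytic function $u$ on an open set is \emph{algebraic of degree at most} $D$ if $P(x,u(x))=0$ for some non-zero polynomial $P$ of degree at most $D$.

\begin{cor}\label{volume}
Let $V\subseteq\R^n$ be open and let $u_1,\dots,u_M:V\to[-1,1]$ be algebraic of degree at most $D$. Then
\[
\int_{V\cap\{\rho>0\}}\det\Big(q_x+\sum_{i=1}^M(du_i)^2\Big)^{1/2}dx\leq C(n,M,D).
\]
\end{cor}
\begin{proof}
By the Cauchy--Binet formula, the integrand is at most $\rho$ plus the sum of the functions $\rho^{(n-l)/n}\|du\|_\omega$, where $u$ runs through the subfamilies with $1\leq l\leq n$ members. Consider for example $u=(u_1,\dots,u_l)$.

Let $P_i(x,s)$ be a polynomial that annihilates $u_i$. On each connected component of $V$ there is a least $m_i$ such that $\partial_s^{m_i}P_i(x,u_i(x))$ is not identically zero, and $1\leq m_i\leq D$. Split $V$ into at most $D^l$ open sets according to the $m_i$, replace $P_i$ by $\partial_s^{m_i-1}P_i$, and remove a null set. We may then assume that $P_i(x,u_i(x))=0$ and $\partial_sP_i(x,u_i(x))\neq0$ on $V$.

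For $s\in[-1,1]^l$, the level set $\{u=s\}$ lies in the zero set of $P=(P_i(\cdot,s_i))_i$. On that level set each $dP_i$ is a non-zero multiple of $du_i$. Hence $\|du\|_\omega/\|du\|=\|dP\|_\omega/\|dP\|$ wherever $\|du\|\neq0$. The coarea formula and Lemma \ref{visibility} give
$\int_V\rho^{(n-l)/n}\|du\|_\omega\,dx\leq C_n(2D)^l$.
\end{proof}

Recall that a Nash map is an analytic semialgebraic map, \cite{BCR}. If $F\in\Fl$ and $A$ is a linear automorphism of $\gc/F^0$ that preserves the filtration, put
\[
\Delta(A)=\prod_{j>0}\big|\det\big(A|_{F^{-j}/F^{-j+1}}\big)\big|^{-\psi_j}.
\]

\begin{pro}\label{schur}
Let $X\subseteq\g$ be open, let $\Omega\subseteq X\times X$ be open and semialgebraic, and let $F:\Omega\to\Fl$ be a Nash map. Let $\theta:X\to\mathrm{GL}(\g)$ be continuous, with $|\det\theta|$ bounded above and away from zero. Suppose that for each $(x,y)\in\Omega$ there are automorphisms $A$, $A'$ of $\gc/F^0(x,y)$, preserving the filtration, such that
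\[
\partial_yF(w)=A^{-1}(\theta_yw+F^0),\qquad\partial_xF(w)=A'^{-1}(\theta_xw+F^0)\qquad(w\in\g).
\]
If $K$ is a Borel function on $\Omega$ with $0\leq K\leq\min(\Delta(A),\Delta(A'))$, then
\[
\iint_\Omega K(x,y)f(x)f(y)\,dx\,dy\leq C\,\|f\|_{p_d}^2\qquad(f\geq0).
\]
\end{pro}
\begin{proof}
Identify $\g$ with $\R^n$. We may assume that $f$ is a Borel function with bounded support and that $\|f\|_{p_d}=1$. Let $\rho=f^{p_d}$ and let $q_x$ be as above. Only the points where $\rho>0$ will be considered. We extend a quadratic form $Q$ on $\g$ to the Hermitian form $Q(w+iw')=Q(w)+Q(w')$ on $\gc$. Let $\tilde q_x$ be the extension of $q_x\circ\theta_x^{-1}$. Then $v(\tilde q_x)$ is comparable to $\rho(x)$.

Fix $x$ and a $\tilde q_x$-orthonormal basis of $\gc$. Let $u_1(y),\dots,u_M(y)$ be the real and imaginary parts of the matrix entries of the $\tilde q_x$-orthogonal projections onto the proper non-zero subspaces $F^i(x,y)$. These functions are bounded by $1$. They are Nash functions of $x$, $y$ and the basis, so they are algebraic in $y$ of a degree that is bounded independently of $x$ and of the basis. Set
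\[
J(x,y)=\det\Big(q_y+\sum_m(du_m)^2\Big)^{1/2}.
\]
By Corollary \ref{volume}, $\int J(x,y)\,dy\leq C$, with $C$ independent of $x$ and $f$.

If a subspace moves with velocity $S$, then the orthogonal projection onto it has derivative $S+S^*$. So $\sum_mdu_m(w)^2=2\eta_{\tilde q_x}(A^{-1}\theta_yw)$ for $w\in\g$, where \eqref{eta} is formed with $F=F(x,y)$. Let $Q$ be the Hermitian extension of $(q_y+\sum_m(du_m)^2)\circ\theta_y^{-1}$. Any positive Hermitian form $\eta$ satisfies $\eta(b+ib')\leq2\eta(b)+2\eta(b')$. Therefore
\[
Q\geq\tilde q_y+\eta_{\tilde q_x}\circ A^{-1}\quad\text{on }\gc .
\]
Thus $v_i(Q)\geq v_i(\tilde q_y)$ for all $i$, and
\[
v_{-j}(Q)\geq v_{-j}(\eta_{\tilde q_x})\,\big|\det\big(A|_{F^{-j}/F^{-j+1}}\big)\big|^{-1}\qquad(j>0).
\]
For each $j>0$ we take the geometric mean of these two bounds, with the weights $1-\psi_j$ and $\psi_j$. Since $J$ is comparable to $\prod_iv_i(Q)$, we obtain, using Corollary \ref{filtered} in the second line,
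\begin{align*}
J(x,y)&\geq c\,\rho(y)\,\Delta(A)\prod_{j>0}\Big(\frac{v_{-j}(\eta_{\tilde q_x})}{v_{-j}(\tilde q_y)}\Big)^{\psi_j}\\
&\geq c\,K(x,y)\,\rho(y)\rho(x)^{-d/n}\prod_{j>0}\Big(\frac{v_{-j}(\tilde q_x)}{v_{-j}(\tilde q_y)}\Big)^{\psi_j}.
\end{align*}

Now exchange the roles of $x$ and $y$, keeping the same filtration $F(x,y)$. We get a function $J'$ with $\int J'(x,y)\,dx\leq C$. It satisfies the analogous lower bound, in which the last product is inverted. Hence
\[
JJ'\geq c\,K^2\big(\rho(x)\rho(y)\big)^{1-d/n}.
\]
Since $f=\rho^{1-d/(2n)}$, this shows that
\[
K(x,y)f(x)f(y)\leq C\big(\rho(x)J(x,y)\big)^{1/2}\big(\rho(y)J'(x,y)\big)^{1/2}.
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{thm}\label{HLS}
\begin{enumerate}
\item[(a)] For all measurable $f\geq0$ on $\g$,
\[
\iint_{\g\times\g}k(x-y)f(x)f(y)\,dx\,dy\leq C\,\|f\|_{p_d}^2 .
\]
\item[(b)] Let $\G$ be a Lie group with Lie algebra $\g$. There is a neighborhood $V$ of the identity such that, for all measurable $f\geq0$ on $V$,
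\[
\iint_{V\times V}k\big(\log(g'^{-1}g)\big)f(g)f(g')\,dg\,dg'\leq C\,\|f\|_{p_d}^2 .
\]
\end{enumerate}
\end{thm}
\begin{proof}
(a) The pairs $(z,h')$, where $z\in\g$ is regular semisimple, $h'\in\Gc.h$ and $[z,h']=0$, form a finite semialgebraic covering of the regular semisimple set. Its fibers are copies of $Wh$. Up to a null set, the base is a finite union of open semialgebraic cells, and over each cell the covering is a union of Nash sections. Let $h'(z)$ be one of them, and let $F(z)\in\Fl$ be the filtration defined by $\ad h'(z)$. The corresponding term of \eqref{kernel} equals $\Delta(\ad z)$.

Along a curve $z(t)$, write $h'(z(t))=a(t).h'(z(0))$, where $a(t)\in\Gc$, $a(0)=1$ and $a'(0)=b$. Then $a(t)^{-1}.z(t)$ centralizes $h'(z(0))$. Differentiating at $t=0$, we get $z'+[z,b]\in F^0$. Thus $dF(z')=-(\ad z)^{-1}(z'+F^0)$. So Proposition \ref{schur} applies to the map $(x,y)\mapsto F(x-y)$, with $\theta=1$, $A=\ad(x-y)$ and $A'=-A$. Summing over the cells and the sections proves (a).

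(b) The statement is local, so we may replace $\G$ by the adjoint group, which is a Nash submanifold of $\mathrm{End}(\g)$. Let $s$ be a Nash chart from a small ball $X\subseteq\g$ onto a neighborhood of the identity. Set $\theta_x=s(x)^{-1}ds_x$ and $\gamma=s(y)^{-1}s(x)$. For $\gamma$ near the identity, the condition $[\log\gamma,h']=0$ is equivalent to the algebraic condition $\gamma.h'=h'$. Hence we obtain finitely many Nash maps $h'(\gamma)$ and $F(\gamma)$, as in (a).

This time $a(t)^{-1}\gamma(t)a(t)$ centralizes $h'(\gamma(0))$, so that
\[
\gamma^{-1}\gamma'+(1-\Ad\gamma^{-1})b\in F^0 .
\]
If $x$ moves with velocity $w$, then $\gamma^{-1}\gamma'=\theta_xw$. If $y$ does, then $\gamma^{-1}\gamma'=-\Ad\gamma^{-1}\,\theta_yw$. Hence Proposition \ref{schur} applies with $A'=\Ad\gamma^{-1}-1$ and $A=\Ad\gamma-1$. Near the identity $|e^{\pm\alpha(\log\gamma)}-1|$ is comparable to $|\alpha(\log\gamma)|$. Therefore both $\Delta(A)$ and $\Delta(A')$ are comparable to the corresponding term of $k(\log\gamma)$.
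\end{proof}

\section{The restriction theorems for an orbit and for a unitary representation}\label{sec:restriction}

\begin{thm}\label{main}
Let $\g$ be a real simple Lie algebra of dimension $n$, let $\Or\subseteq\g$ be a nilpotent orbit of dimension $2d>0$, and let $1\leq p\leq\infty$. Then \eqref{restriction} holds if and only if $p=2n/(2n-d)$. In the dual form,
\[
\|\widehat{u\mu_\Or}\|_{L^{2n/d}(\g)}\leq C\,\|u\|_{L^2(\mu_\Or)} .
\]
\end{thm}
\begin{proof}
The orbit $\Or$ is a cone and its symplectic form is homogeneous of degree one. Hence $\mu_\Or(tE)=t^d\mu_\Or(E)$ for $t>0$. In particular $\mu_\Or$ is tempered. Replacing $f$ by $f(\cdot/t)$ multiplies the two sides of \eqref{restriction} by $t^{n-d/2}$ and by $t^{n/p}$. This proves the necessity.

Let $\Oc=\Gc.\Or$. By Theorem \ref{known}(a) and Lemma \ref{type}, $\hat\mu_\Or$ is a locally integrable function with numerators of type $\Oc$. Both $\hat\mu_\Or$ and $k$ are invariant and homogeneous of degree $-d$. So Proposition \ref{bound} shows that $|\hat\mu_\Or|\leq Ck$ almost everywhere on $\g$. By Theorem \ref{HLS}(a),
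\[
\int|\hat f|^2\,d\mu_\Or=\iint\hat\mu_\Or(x-y)f(x)\overline{f(y)}\,dx\,dy\leq C\,\|f\|_{p_d}^2 .\qedhere
\]
\end{proof}

Let $\G$ be a connected Lie group with Lie algebra $\g$ and with finite center. Let $\Pi$ be an infinite dimensional irreducible unitary representation of $\G$, of Gelfand--Kirillov dimension $d$, with character $\Theta$. The associated variety of the annihilator of $\Pi$ is the closure of a nilpotent orbit $\Oc$ of dimension $2d$, \cite{Joseph, Vogan}.

Let $j$ be the Jacobian of the exponential map. By \cite{HC2}, $\vartheta=j^{1/2}\,\Theta\circ\exp$ is a locally integrable function near $0$. On each chamber it equals $\phi/\pi$ near $0$, where $\phi$ is an exponential polynomial. The homogeneous components of the functions $\phi$ give an asymptotic expansion in $L^1_{\mathrm{loc}}(\g)$,
\begin{equation}\label{expansion}
\vartheta(tz)\sim\sum_mt^mT_m(z)\qquad(t\to0^+),
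\end{equation}
where $T_m$ is invariant, tempered and homogeneous of degree $m$. We need two results of Barbasch and Vogan \cite{BV}. First, each $\hat T_m$ is supported in $\overline\Oc\cap\g$. Second, the leading term of \eqref{expansion} has degree $-d$, and $\hat T_{-d}$ is a non-zero linear combination of the invariant measures on the orbits in $\Oc\cap\g$. In particular $\Oc$ meets $\g$.

(We recall why the first result holds for every $m$. Let $u$ belong to the annihilator of $\Pi$. Insert \eqref{expansion} into the corresponding differential equation for $\vartheta$. This expresses $\partial(\gr u)T_m$ by differential operators with polynomial coefficients applied to the $T_{m'}$ with $m'<m$. The claim follows by induction on $m$.)

\begin{thm}\label{HS}
Let $1\leq p\leq\infty$. Then $\Pi(f)$ is a Hilbert--Schmidt operator for every compactly supported $f\in L^p(\G)$ if and only if $p\geq2n/(2n-d)$.
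\end{thm}
\begin{proof}
By Lemma \ref{type}, the homogeneous components of each $\phi$ are of type $\Oc$. Hence so is $\phi$. Proposition \ref{bound} shows that $|\Theta(\exp z)|\leq Ck(z)$ almost everywhere near $0$. Let $f$ be smooth and supported in a small neighborhood of the identity. By Theorem \ref{HLS}(b),
\begin{equation}\label{trace}
\|\Pi(f)\|_{HS}^2=\iint\Theta(g'^{-1}g)f(g)\overline{f(g')}\,dg\,dg'\leq C\,\|f\|_{p_d}^2 .
\end{equation}
Since $\|\Pi(f)\|\leq\|f\|_1$, this estimate extends by approximation to all $f\in L^{p_d}(\G)$ supported in a smaller neighborhood. If $p\geq p_d$, then a compactly supported element of $L^p(\G)$ is a finite sum of left translates of such functions. A translation multiplies $\Pi(f)$ by a unitary operator. This proves the sufficiency.

Conversely, suppose that the property holds for $p$. By the closed graph theorem, $\|\Pi(f)\|_{HS}\leq C\|f\|_p$ for $f$ supported in a fixed compact neighborhood of the identity. Choose $f\in C_c^\infty(\g)$ such that
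\[
a=\iint T_{-d}(x-y)f(x)\overline{f(y)}\,dx\,dy\neq0 .
\]
This is possible by polarization, because $T_{-d}\neq0$. For small $t>0$ define $f_t(\exp x)=f(x/t)$. The maps $t^{-1}\log(\exp(-ty)\exp(tx))$ converge to $x-y$, with their derivatives, uniformly on compact sets. Hence \eqref{expansion} and the equality in \eqref{trace} give $\|\Pi(f_t)\|_{HS}^2=t^{2n-d}(a+o(1))$, for compatible normalizations of the measures. On the other hand $\|f_t\|_p^2\leq Ct^{2n/p}$. Therefore $2n-d\geq2n/p$.
\end{proof}

\section*{Appendix A}
\setcounter{thm}{0}
\renewcommand{\thethm}{A.\arabic{thm}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

This appendix contains the proof of Lemma \ref{roots}. If $\gc$ is not simple, then it is the sum of two simple ideals, which are exchanged by the conjugation with respect to $\g$. Since $\Oc$ meets $\g$, each ideal accounts for one half of $n$ and one half of $d$. Both sides of the inequality are then additive over the two ideals. So we assume that $\Phi$ is irreducible, and $n=|\Phi|+r$.

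For a parabolic subsystem $R$, let $m(R)$ be the number of the roots outside $R\cup R^\perp$. Then \eqref{N} reads $N(R)=|R|+\frac12m(R)+\rank R$. It is clear from \eqref{N} that $N(R)$ increases with $R$ and that $N(\Phi)=n$.

\begin{lem}\label{count}
For every parabolic subsystem $R$,
\[
\big(n-N(R)\big)|R|\leq\tfrac12N(R)\,m(R).
\]
\end{lem}
\begin{proof}
We may assume that $\emptyset\neq R\neq\Phi$. Put $m=m(R)$, $r_1=\rank R$ and $r_2=r-r_1$. Since $n-N(R)=|R^\perp|+r_2+\frac12m$, the claim is equivalent to
\begin{equation}\label{star}
m(m+2r_1)-4|R|\big(|R^\perp|+r_2\big)\geq0 .
\end{equation}
Let $\kappa=|\Phi|/r$ be the Coxeter number, and set
\[
\kappa_1=|R|/r_1,\qquad\kappa_2=|R^\perp|/r_2,\qquad\epsilon=\kappa-\kappa_1-\kappa_2 .
\]
Then $m=m_1+m_2$, where $m_1=r_1(\kappa-\kappa_1)=r_1(\kappa_2+\epsilon)$ and $m_2=r_2(\kappa-\kappa_2)=r_2(\kappa_1+\epsilon)$. From the identity
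\[
m(m+2r_1)=4(m_1+r_1)m_2+(m_1+r_1-m_2)^2-r_1^2
\]
we see that the left hand side of \eqref{star} equals
\[
4r_1r_2\,\epsilon\,(\kappa+1)+(m_1+r_1-m_2)^2-r_1^2 .
\]
Since $\kappa>r$, this is non-negative if $\epsilon\geq1$. It vanishes if $\epsilon=0$ and $m_1=m_2$. We check that one of these two cases always occurs. Notice that $R^\perp$ is a parabolic subsystem of rank at most $r_2$. Hence each $\kappa_i$ is at most the largest Coxeter number of a component of the corresponding subsystem.

\smallskip
\emph{Type $A_r$}, $\kappa=r+1$. Here $\kappa_1\leq r_1+1$. The roots of $R^\perp$ involve only the coordinates that do not occur in $R$, and there are at most $r_2$ of those. So $\kappa_2\leq r_2-1$ and $\epsilon\geq1$.

\smallskip
\emph{Types $B_r$ and $C_r$}, $\kappa=2r$. A parabolic subsystem is a product of systems of type $A$ and at most one system of type $B$ or $C$. If its rank is at most $l$, then it has either exactly $2l^2$ or at most $2l^2-l$ elements. Thus $\epsilon\geq1$, unless $\kappa_1=2r_1$ and $\kappa_2=2r_2$. In that case $\epsilon=0$ and $m_1=m_2=2r_1r_2$.

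\smallskip
\emph{Type $D_r$}, $r\geq4$, $\kappa=2r-2$. All the components have type $A$ or $D$, so
\begin{equation}\label{AD}
\kappa_i\leq\max(r_i+1,2r_i-2).
\end{equation}
This gives $\epsilon\geq1$ if $R^\perp$ is empty, and also if $r_1,r_2\geq2$ and $r\geq5$. If $R^\perp$ is not empty, then each of $R$ and $R^\perp$ is orthogonal to a root, so it lies in a subsystem of type $A_1\times D_{r-2}$. For $r=4$ this forces $\kappa_1,\kappa_2\leq2$. If one of the $r_i$ equals $1$, then
\[
\kappa_1+\kappa_2\leq2+\frac{2+2(r-2)(r-3)}{r-1}\leq2r-3 .
\]

\smallskip
\emph{Type $E_6$}, $\kappa=12$. Again \eqref{AD} holds, and one of the $r_i$ is at least $3$. So $\kappa_1+\kappa_2\leq10$.

\smallskip
\emph{Types $G_2$, $F_4$, $E_7$, $E_8$}. Here $\kappa\geq2r+2$. A proper parabolic subsystem of rank $l$ has at most $2l^2$ elements, with the single exception of $E_7\subseteq E_8$. So $\kappa_1+\kappa_2\leq2r$, or else $\kappa_1+\kappa_2\leq20$ and $\kappa=30$.
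\end{proof}

\begin{proof}[Proof of Lemma \ref{roots}]
For $S\subseteq\Phi$ write $\psi(S)=\sum_{\alpha\in S}\psi(\alpha)$. Since $\psi(\Phi)=2d$, we must show that
\begin{equation}\label{transport}
\big(n-N(R)\big)\psi(R)\leq N(R)\,\psi(\Phi\setminus R).
\end{equation}
Let $\bar\psi$ be the average of $\psi$ over the Weyl group of $R$. Suppose that $\alpha\in R$ and $\beta\in\Phi$ are not orthogonal. Then $\beta-s_\alpha\beta$ is a non-zero integer multiple of $\alpha$. The function $\psi$ is even, subadditive and non-decreasing along rays. Hence $\psi(\alpha)\leq\psi(\beta)+\psi(s_\alpha\beta)$. Averaging gives
\begin{equation}\label{double}
\bar\psi(\alpha)\leq2\bar\psi(\beta).
\end{equation}

For $t>0$, let $R^t$ be the union of the irreducible components of $R$ that contain a root with $\bar\psi>t$. This is a parabolic subsystem. Let $\beta$ be a root outside $R^t\cup(R^t)^\perp$. Then $\beta\notin R$, because the other components of $R$ are orthogonal to $R^t$. In an irreducible component, the Weyl group orbit of any root spans the component. So $\beta$ is not orthogonal to some $\alpha\in R$ with $\bar\psi(\alpha)>t$, and $2\bar\psi(\beta)>t$ by \eqref{double}. Consequently
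\[
\psi(R)\leq\int_0^\infty|R^t|\,dt,\qquad\int_0^\infty m(R^t)\,dt\leq2\psi(\Phi\setminus R).
\]
Since $N(R^t)\leq N(R)\leq n$, Lemma \ref{count} gives
\[
\big(n-N(R)\big)|R^t|\leq\big(n-N(R^t)\big)|R^t|\leq\tfrac12N(R)\,m(R^t).
\]
Integrating over $t$, we obtain \eqref{transport}.
\end{proof}

\end{document}
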